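\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Cd}{\mathbb C^d}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[From scalar to matrix weights]{Matrix-weighted norm estimates follow from scalar ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every matrix $A_p$ weight is equivalent to a superposition of scalar $A_p$ weights acting in fixed directions. For $p=2$, the matrix $A_2$ weights are exactly the sums $\sum_jw_j\xi_j\xi_j^*$ with constant vectors $\xi_j$ and scalar weights $w_j$ of uniformly bounded $A_2$ characteristic. Hence an inequality between sublinear operators that holds for all scalar $A_p$ weights holds for all matrix $A_p$ weights. This is proved for every family of conditional expectations that satisfies the scalar maximal and reverse H\"older inequalities, so it covers cubes, rectangles and regular filtrations. For irregular filtrations the decomposition can fail. We show by a second argument that scalar estimates for linear operators still imply matrix estimates on every filtration, with an explicit polynomial loss.
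\end{abstract}

\maketitle

\section{Introduction}
Weighted norm inequalities are a basic tool of harmonic analysis and of martingale theory. Muckenhoupt's $A_p$ condition governs the boundedness of maximal functions, singular integrals and square functions on the spaces $L_p^w$; see \cite{HMW,GR,Jaw}. For instance, Chen, Jiao, Quan and Wu \cite{CJQW} recently proved that the martingale square function $S$ of an arbitrary filtration satisfies
\begin{equation}\label{square}
\|Sf\|_{L_p^w}\lesssim_p[w]_{A_p}^{\max\{\frac12,\frac1{p-1}\}}\|f\|_{L_p^w},\qquad 1<p<\infty .
\end{equation}

Prediction theory leads to the same questions for a matrix weight $W$ and the norm $\|f\|_{L_p(W)}=\|W^{1/p}f\|_{L_p}$. Here the scalar theorems have had to be proved again. This was done for the Hilbert transform by Treil and Volberg \cite{TV}, Nazarov and Treil \cite{NT} and Volberg \cite{Vol}, and for the maximal function by Christ and Goldberg \cite{CG,Gol}. Bi-parameter operators were treated in \cite{DKPS,Vuo}. The matrix version of \eqref{square}, with the exponent $\max\{\frac12+\frac1{p(p-1)},\frac1{p-1}\}$, is the second main result of \cite{CJQW}.

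Two general principles are available. The extrapolation theorem of Bownik and Cruz-Uribe \cite{BC} changes the exponent $p$, but its hypothesis is already a matrix-weighted estimate. Convex body domination, introduced by Nazarov, Petermichl, Treil and Volberg \cite{NPTV}, implies matrix-weighted estimates, and Laukkarinen and Lorist \cite{LL} showed that it follows from scalar sparse domination. Their theorem is the closest predecessor of our results that we know of. It starts from a sparse bound, which leaves the following question.

\medskip
\begin{center}
\textsf{Does an inequality that holds for all scalar $A_p$ weights\\ hold for all matrix $A_p$ weights?}
\end{center}
\medskip

\noindent There are reasons for doubt. Lauzon and Treil \cite{LT} showed that the matrix $A_2$ condition does not follow in general from the $A_2$ conditions for the scalar weights $\langle We,e\rangle$ and $\langle W^{-1}e,e\rangle$. Moreover, the sharp bounds for the Hilbert transform are larger for matrix weights than for scalar ones \cite{DPTV,JQWX}. We show that the answer is nevertheless positive.

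Let $(\Omega,\mathcal F,\mu)$ be a measure space, and let $(\mathcal F_n)_{n\ge1}$ be sub-$\sigma$-algebras on which $\mu$ is $\sigma$-finite. They need \emph{not} increase. Let $\E_n$ be the conditional expectations and put $Mf=\sup_n\E_n|f|$. For $1<q<\infty$ and a measurable function $0<w<\infty$, we write $w\in A_q$ if
$$[w]_{A_q}=\sup_n\big\|\E_n(w)\,(\E_nw^{-\frac1{q-1}})^{q-1}\big\|_{L_\infty}<\infty.$$
We call $(\mathcal F_n)$ \emph{admissible} if for all $1<q<\infty$ and $Q\ge1$ there are $C,\eta>0$ such that $[w]_{A_q}\le Q$ implies
\begin{align}
\|Mf\|_{L_q^w}&\le C\|f\|_{L_q^w}&&\text{for all } f,\tag{M}\label{M}\\
\E_n(w^{1+\eta})&\le C(\E_nw)^{1+\eta}&&\text{for all } n.\tag{RH}\label{RH}
\end{align}
Both conditions concern scalar weights only. Regular filtrations generating $\mathcal F$ are admissible, and so is the Brownian filtration at rational times \cite{DM,Jaw}. A countable basis of sets $(I_n)$ fits into this setting if $\mathcal F_n$ is generated by $I_n$ and the measurable subsets of its complement. Taking rational vertices, we obtain admissible families from cubes, from rectangles with sides parallel to the axes \cite[Chapter IV]{GR}, and from Zygmund rectangles \cite{Fef,FP}.

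A matrix weight is a measurable function $W$, with values in the positive definite $d\times d$ matrices, such that $\E_n\|W\|<\infty$ a.e.\ for every $n$. Let $0<p<\infty$ and $1<q<\infty$. We write $W\in A_{p;q}$ if there are a constant $Q$ and invertible $\mathcal F_n$-measurable matrix functions $R_n$ such that
\begin{equation}\label{defA}
\E_n\|W^{\frac1p}R_n^{-1}\|^p\le1,\qquad
\Big(\E_n\|R_nW^{-\frac1p}\|^{\frac p{q-1}}\Big)^{q-1}\le Q,\qquad n\ge1 .
\end{equation}
The infimum of such $Q$ is denoted by $[W]_{A_{p;q}}$. Up to constants, the best choice of $R_n$ is the reducing matrix of $W$. Thus $A_p:=A_{p;p}$ is the usual matrix $A_p$ class, with an equivalent characteristic; see \cite[Lemmas 2.1 and 2.4]{CJQW}. Our first main result describes these classes in scalar terms.

\begin{thmx}\label{A}
Let $(\mathcal F_n)$ be admissible, $0<p<\infty$ and $1<q<\infty$. A matrix weight $W$ belongs to $A_{p;q}$ if and only if there are vectors $\xi_j\in\Cd$, scalar weights $w_j$ with $\sup_j[w_j]_{A_q}<\infty$, and a constant $K$ such that, for a.e.\ $x$,
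\begin{equation}\label{dec}
|W^{\frac1p}(x)v|^p\le\sum_{j\ge1}w_j(x)|\langle v,\xi_j\rangle|^p\le K|W^{\frac1p}(x)v|^p,\qquad\forall v\in\Cd .
\end{equation}
One can take $K$ depending only on $p,d$, with $\sup_j[w_j]_{A_q}$ bounded in terms of $p,q,d$, $[W]_{A_{p;q}}$ and the family. For $p=2$ one can take $K=1$, that is,
$$W=\sum_{j\ge1}w_j\,\xi_j\xi_j^* .$$
\end{thmx}

The vectors $\xi_j$ do not depend on $x$. For example, the Treil--Volberg theorem for the Hilbert transform $\mathcal H$ now follows from the Hunt--Muckenhoupt--Wheeden theorem:
$$\|\mathcal Hf\|_{L_2(W)}^2=\sum_j\|\mathcal H\langle f,\xi_j\rangle\|_{L_2^{w_j}}^2\le C\sum_j\|\langle f,\xi_j\rangle\|_{L_2^{w_j}}^2=C\|f\|_{L_2(W)}^2 .$$
Linearity is not needed. By a \emph{field of seminorms} we mean a function $N:\Omega\times\Cd\to[0,\infty)$ that is measurable in the first variable and a seminorm in the second. With $e_1,\dots,e_d$ the standard basis, put
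$$N_W(x)=\sum_{i=1}^dN\big(x,W^{\frac1p}(x)e_i\big).$$

\begin{thmx}\label{B}
Let $(\mathcal F_n)$ be admissible, $0<p<\infty$ and $1<q<\infty$. Suppose that two fields of seminorms satisfy
$$\|N(\cdot,e)\|_{L_p^w}\le\varphi([w]_{A_q})\|N'(\cdot,e)\|_{L_p^w},\qquad\forall e\in\Cd,\ \forall w\in A_q,$$
where $\varphi$ is nondecreasing. Then every $W\in A_{p;q}$ satisfies
$$\|N_W\|_{L_p}\lesssim_{p,d}\varphi(Q')\|N'_W\|_{L_p},$$
where $Q'$ depends only on $p,q,d$, $[W]_{A_{p;q}}$ and the family.
\end{thmx}

One applies this with $N(x,e)=|T\langle f,e\rangle(x)|$, where $T$ is a sublinear operator and $f$ is $\Cd$-valued. If $T$ is the identity, then $N_W\approx_d|W^{1/p}f|$. If $T=M$ or $T=S$, then $N_W$ is equivalent to the Christ--Goldberg maximal function or to the square function $S_W$ of \cite{CJQW}, evaluated at $W^{1/p}f$. In particular, the Christ--Goldberg theorem holds for every admissible family. Likewise, the estimates of Fefferman and Pipher \cite{FP} for singular integrals with Zygmund dilations extend to matrix weights. The second index covers inequalities that hold for other weight classes. For instance, Rubio de Francia's inequality for arbitrary intervals \cite{RdF} extends to $W\in A_{p;p/2}$ for $p>2$.

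A general filtration satisfies \eqref{M} but not \eqref{RH}, and Theorem \ref{A} can then fail (Proposition \ref{example}). Our third result shows that linear estimates transfer all the same. For a Banach space $Y$, we give $Y^d$ the $\ell_p$ norm and let matrices act on it in the natural way.

\begin{thmx}\label{C}
Let $(\mathcal F_n)$ be an arbitrary filtration on a probability space, let $1<p<\infty$, and let $T:L_p\to L_p(Y)$ be linear. Suppose that
\begin{equation}\label{hyp}
\|Tf\|_{L_p^w(Y)}\le\varphi([w]_{A_p})\|f\|_{L_p^w},\qquad\forall f\in L_p,\ \forall w\in A_p,
\end{equation}
where $\varphi$ is nondecreasing. Then for all $W\in A_p$ and $f\in L_p(\Cd)$, with $T$ acting on each coordinate,
$$\|W^{\frac1p}Tf\|_{L_p(Y^d)}\lesssim_{p,d}[W]_{A_p}^{\frac1{p(p-1)}+\frac1{p'}}\,\varphi\big(C_{p,d}[W]_{A_p}\big)\,\|W^{\frac1p}f\|_{L_p}.$$
\end{thmx}

Suitable choices of $Y$ give maximal functions, square functions and variation norms. For example, the weighted L\'epingle inequality \cite{ZK} holds with matrix weights. A loss in the characteristic is unavoidable: for $p=2$ our factor is $[W]_{A_2}$, and the Haar shift requires $[W]_{A_2}^{1/2}$ by \cite{Pet,DPTV}. We do not determine the optimal loss, and for the square function the direct proof in \cite{CJQW} gives a better exponent.

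These theorems also have a purely scalar consequence. For $u,v\in A_p$ and a function $b$ with $\E_n|b|<\infty$ for all $n$, put
$$\|b\|_{u,v}=\sup_n\bigg\|\Big(\frac{\E_n(|b-\E_nb|^pv)}{\E_nu}\Big)^{\frac1p}+\Big(\frac{\E_n(|b-\E_nb|^{p'}u^{1-p'})}{\E_nv^{1-p'}}\Big)^{\frac1{p'}}\bigg\|_{L_\infty}.$$
For cubes this is equivalent to Bloom's weighted BMO norm \cite{Blo,HLW}.

\begin{corx}\label{D}
Let $(\mathcal F_n)$ be admissible, or a filtration on a probability space. Let $1<p<\infty$, and let $T$ be any linear operator on $L_p$ satisfying \eqref{hyp}. If $u,v\in A_p$ and $f,bf\in L_p$, then
$$\|bTf-T(bf)\|_{L_p^v}\le C\|b\|_{u,v}\|f\|_{L_p^u},$$
where $C$ depends only on $p,\varphi,[u]_{A_p},[v]_{A_p}$ and the family.
\end{corx}

Thus Bloom's commutator inequality holds for every linear operator with $A_p$ bounds. For cubes, Isralowitz, Pott and Treil \cite{IPT} proved this assuming matrix-weighted bounds for $T$, and we use their reduction to a $2\times2$ weight.

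The proof of Theorem \ref{A} partitions $\Omega$ according to the value of $W$. We fix a net $(V_j)$ of constant matrices and consider the sets $F_j$ on which $W^{1/p}$ is close to $V_j$. Each $\chi_{F_j}$ is then enlarged to a scalar $A_q$ weight, and the difficulty is to sum the tails over $j$. Maximal inequalities control such sums in $\ell_t$ for $t>1$, but not in $\ell_1$. Since the net grows at most exponentially in its natural metric, the reverse H\"older inequality pays for the passage from $\ell_t$ to $\ell_1$. The classical tools that we use are the C\'ordoba--Fefferman selection \cite{CF} and Rubio de Francia's iteration algorithm \cite{GR}. In the proof of Theorem \ref{C}, the conditional sparsity of principal sets replaces \eqref{RH}, as it does in \cite{CJQW}.

Section \ref{s2} introduces the net and the scalar weights attached to $W$. Section \ref{s3} proves two maximal inequalities, which are used in Section \ref{s4} to construct the weights $w_j$. Theorems \ref{A} and \ref{B} are proved in Section \ref{s5}, Theorem \ref{C} in Section \ref{s6}, and Corollary \ref{D} in Section \ref{s7}.

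We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $w(E)=\int_Ew\,d\mu$. Subscripts on $\lesssim$ and $\approx$ list all the parameters on which the constant depends. In Sections \ref{s2}--\ref{s5}, constants without subscripts may depend on the exponents, on $d$, on $[W]_{A_{p;q}}$ and on the family, but never on $n$ or $j$.

\section{Preliminaries}\label{s2}
Throughout, $0<p<\infty$, $1<q<\infty$ and $a=1/(q-1)$.

\subsection{Scalar weights}
We use three elementary facts. First, $[w^{-a}]_{A_{q'}}=[w]_{A_q}^a$. Second, if $\E_nU\le C_0U$ for all $n$, then $[U]_{A_t}\le C_0$ for all $1<t<\infty$. Third, the set $\{w:[w]_{A_q}\le Q'\}$ is convex, because it is defined by the inequalities $\E_nw\le Q'(\E_nw^{-a})^{-1/a}$, whose right sides are concave in $w$. By Fatou's lemma, this set is closed under a.e.\ limits that are positive and finite.

\subsection{A net of matrices}
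For invertible matrices $A,B$, put
$$[A:B]=\|AB^{-1}\|^p=\sup_{v\ne0}\frac{|Av|^p}{|Bv|^p},\qquad\Delta(A,B)=\max\{[A:B],[B:A]\}\ge1 .$$
We have $[A:B]\le[A:B'][B':B]$, and $\Delta$ is submultiplicative in the same sense.

\begin{lemma}\label{net}
Let $D=4d^2/p+1$. There are positive definite matrices $(V_j)_{j\ge1}$ such that every invertible $B$ satisfies
$$\min_j\Delta(V_j,B)\le2\qquad\text{and}\qquad\sum_j\Delta(V_j,B)^{-D}\lesssim_{p,d}1 .$$
\end{lemma}

\begin{proof}
Take a maximal family of positive definite matrices with $\Delta(V_i,V_j)>2$ for $i\ne j$. The first property follows from maximality, since $\Delta(V_j,B)=\Delta(V_j,(B^*B)^{1/2})$.

Let $t\ge1$ and consider the indices with $\Delta(V_j,B)\le t$. The matrices $X_j=V_jB^{-1}$ satisfy $\|X_j^{\pm1}\|\le t^{1/p}$. For two distinct such indices, taken in a suitable order,
$$2^{1/p}<\|X_iX_j^{-1}\|\le1+t^{1/p}\|X_i-X_j\|.$$
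Comparing volumes in $\mathbb R^{2d^2}$, we see that there are at most $C_{p,d}\,t^{4d^2/p}$ such indices. So the family is countable, and summation over $t=2^k$ gives the second property.
\end{proof}

\subsection{Matrix weights}\label{setup}
Fix $W\in A_{p;q}$, and put $L=W^{1/p}$ and $Q=4[W]_{A_{p;q}}$. H\"older's inequality gives $Q\ge1$. Let $F_j$ be the set on which $j$ is the first index with $\Delta(V_j,L)\le2$. These sets partition $\Omega$. Rounding the matrices $R_n$ of \eqref{defA} in the same way, we obtain $\mathcal F_n$-measurable functions $B_n$ with values in $\{V_j\}$ such that
\begin{equation}\label{Bn}
\E_n[L:B_n]\le2,\qquad\E_n\big([B_n:L]^a\big)\le Q^a .
\end{equation}
To treat the two bounds together, put
$$z(A,B)=\max\{[A:B],[B:A]^a\}\ge1,\qquad z_j=z(L,V_j),\qquad Z_n=z(L,B_n).$$
The function $z$ is submultiplicative, and with $\gamma=\max\{a,1/a\}$ we have
\begin{equation}\label{flip}
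z(B,A)\le z(A,B)^\gamma,\qquad\Delta(A,B)\le z(A,B)^\gamma .
\end{equation}

\begin{lemma}\label{rh}
Let $(\mathcal F_n)$ be admissible. There is $\eta\gtrsim1$ such that
$$\E_nZ_n^{1+\eta}\lesssim1\qquad\text{and}\qquad[z_j^{1+\eta}]_{A_{1+\gamma}}\lesssim1\qquad\text{for all }n,j.$$
\end{lemma}

\begin{proof}
By submultiplicativity and \eqref{flip},
$$z(B_n,V_j)Z_n^{-\gamma}\le z_j\le z(B_n,V_j)Z_n .$$
Since $z(B_n,V_j)$ is $\mathcal F_n$-measurable, it follows that
\begin{equation}\label{zj}
[z_j^s]_{A_{1+\gamma}}\le\sup_n\|\E_nZ_n^s\|_{L_\infty}^{1+\gamma},\qquad s>0 .
\end{equation}
By \eqref{Bn}, $\E_nZ_n\le2+Q^a$. Hence \eqref{RH} applies to all the weights $z_j$ with the same constants. On the set $\{B_n=V_j\}\in\mathcal F_n$ we have $Z_n=z_j$, and therefore $\E_nZ_n^{1+\eta}\lesssim(\E_nZ_n)^{1+\eta}\lesssim1$. The second assertion is \eqref{zj} with $s=1+\eta$.
\end{proof}

\section{Principal sets and two maximal inequalities}\label{s3}
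In this section and the next two, $(\mathcal F_n)$ is admissible. Since the family need not increase, stopping times are not available. We obtain conditionally sparse principal sets from the selection procedure of \cite{CF}.

\begin{lemma}\label{select}
Let $G_n\in\mathcal F_n$ for $n\ge1$. There are sets $P_n\in\mathcal F_n$ and pairwise disjoint sets $E_n$ such that
$$E_n\subset P_n\subset G_n,\qquad\chi_{P_n}\le2\E_n\chi_{E_n},\qquad w\Big(\bigcup_nG_n\Big)\le C\,w\Big(\bigcup_nP_n\Big).$$
The last inequality holds for all $1<t<\infty$ and $w\in A_t$, with $C$ depending only on $t$, on an upper bound for $[w]_{A_t}$, and on the family.
\end{lemma}

\begin{proof}
Define inductively
$$\Pi_n=\bigcup_{k<n}P_k,\qquad P_n=G_n\cap\{\E_n\chi_{\Pi_n}\le\tfrac12\},\qquad E_n=P_n\setminus\Pi_n .$$
The sets $E_n$ are disjoint, and $\E_n\chi_{E_n}=\chi_{P_n}(1-\E_n\chi_{\Pi_n})\ge\frac12\chi_{P_n}$. Let $P=\bigcup_nP_n$. Then $\E_n\chi_P=1$ on $P_n$, and $\E_n\chi_P>\frac12$ on $G_n\setminus P_n$. Thus $\bigcup_nG_n\subset\{M\chi_P>\frac12\}$, and \eqref{M} gives the last inequality.
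\end{proof}

For bases of sets, the first maximal inequality goes back to Jawerth \cite{Jaw} and P\'erez \cite{Per}. We write $\E_n^Uf=\E_n(fU)/\E_nU$ and $M_Uf=\sup_n\E_n^U|f|$.

\begin{lemma}\label{MU}
Let $U$ be a weight with $\E_nU\le C_0U$ for all $n$, and let $1<t<\infty$. Then $M_U$ is bounded on $L_t^U$, with a bound depending only on $t$, $C_0$ and the family.
\end{lemma}

\begin{proof}
By interpolation, it suffices to prove the weak type $(t,t)$ for every $t>1$. Let $0\le f\in L_t^U$, $\lambda>0$ and $n_0\ge1$. Put $G_n=\{\E_n^Uf>\lambda\}$ for $n\le n_0$ and $G_n=\emptyset$ otherwise. These sets have finite $U$-measure. Apply Lemma \ref{select} and let $P=\bigcup_nP_n$. Then
\begin{align*}
\lambda U(P)&\le\sum_n\int_{P_n}\E_n(fU)\,d\mu\le2\sum_n\int_{E_n}\E_n(fU)\,d\mu\\
&\le2\int_PM(fU)\,d\mu\le2\Big(\int_\Omega M(fU)^tU^{1-t}\,d\mu\Big)^{\frac1t}U(P)^{\frac1{t'}} .
\end{align*}
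Since $[U^{1-t}]_{A_t}=[U]_{A_{t'}}^{t-1}\le C_0^{t-1}$, condition \eqref{M} gives $U(P)\le C\lambda^{-t}\|f\|_{L_t^U}^t$. By Lemma \ref{select}, a bound of the same form holds for $U(\bigcup_nG_n)$. Now let $n_0\to\infty$.
\end{proof}

The second inequality involves the matrix weight. For cubes, estimates like \eqref{gold} below are proved by stopping times \cite{CG,Gol}. Here we sort the sets by the value of $B_n$ instead.

\begin{lemma}\label{Ms}
Let $s\ge1$ and $r>1$ satisfy $sr\le1+\eta$. Then the operator $\mathcal M_su=\sup_nZ_n^s\,\E_n|u|$ satisfies $\|\mathcal M_su\|_{L_r}\lesssim\|u\|_{L_r}$.
\end{lemma}

\begin{proof}
We first show that arbitrary sets $G_n\in\mathcal F_n$ with union $G$ satisfy
\begin{equation}\label{gold}
\int_\Omega\sup_nZ_n^{1+\eta}\chi_{G_n}\,d\mu\lesssim\mu(G).
\end{equation}
We may assume $\mu(G)<\infty$. For each $j$, apply Lemma \ref{select} to the sets $G_{n,j}=G_n\cap\{B_n=V_j\}$, obtaining $P_{n,j}$ and $E_{n,j}$. On $G_{n,j}$ we have $Z_n=z_j$. The two assertions of Lemma \ref{rh} give
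$$\int_{\bigcup_nG_{n,j}}z_j^{1+\eta}\,d\mu\lesssim\sum_n\int_{P_{n,j}}Z_n^{1+\eta}\,d\mu\lesssim\sum_n\mu(P_{n,j}).$$
Let $\Lambda=4(2+Q^a)$, so that $\E_n\chi_{\{Z_n>\Lambda\}}\le\frac14$. Since $\mu(E_{n,j})\ge\frac12\mu(P_{n,j})$, we get
$$\mu(P_{n,j})\le4\mu(E_{n,j}\cap\{z_j\le\Lambda\}).$$
For fixed $j$ the sets $E_{n,j}$ are disjoint. Hence the left side of \eqref{gold} is at most a constant times $\sum_j\mu(G\cap\{z_j\le\Lambda\})$. By \eqref{flip} and Lemma \ref{net}, each point lies in at most $C_{p,d}\Lambda^{\gamma D}$ of the sets $\{z_j\le\Lambda\}$. This proves \eqref{gold}.

Now apply \eqref{gold} to $G_n=\{\E_n|u|>2^k\}$ for each $k\in\mathbb Z$. Since $Z_n^{sr}\le Z_n^{1+\eta}$,
$$\int_\Omega(\mathcal M_su)^r\,d\mu\lesssim\sum_k2^{(k+1)r}\mu(\{Mu>2^k\})\lesssim\|Mu\|_{L_r}^r .$$
Condition \eqref{M} with $w=1$ finishes the proof.
\end{proof}

\section{Construction of the scalar weights}\label{s4}
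The following proposition is the core of Theorems \ref{A} and \ref{B}.

\begin{proposition}\label{core}
There are scalar weights $w_j$, a constant $Q'\lesssim1$, and a constant $K_0$ depending only on $p,d$, such that
$$w_j\ge\chi_{F_j},\qquad[w_j]_{A_q}\le Q',\qquad\sum_jw_j\,[V_j:L]\le K_0\quad\text{a.e.}$$
\end{proposition}

We first fix the parameters. Choose $0<\eps\le1$ so small that $a\eps<1$ and
\begin{equation}\label{eps}
(1+\gamma\eps)(1+\eps)\le1+\eta,\qquad\frac{1+a\gamma\eps}{1-a\eps}\le1+\eta .
\end{equation}
Then choose $1<t\le2$ with $\eps t'\ge D$, and put
$$s=1+\gamma\eps,\qquad r=1+\eps,\qquad\delta=\eps/t .$$
Finally, let
$$\psi_j=\frac4{[V_j:L]\,\Delta(V_j,L)^\eps},\qquad f_j=\chi_{F_j}+2^{-j}.$$
Note that $\psi_j\ge1$ on $F_j$ and that $\sum_jf_j=2$. The next lemma is an averaged form of Proposition \ref{core}.

\begin{lemma}\label{avg}
There are $Q'\lesssim1$ and $K_0=K_0(p,d)$ with the following property. For every strictly positive $h\in L_1$ there are weights $w_j\ge\psi_jf_j$ such that $[w_j]_{A_q}\le Q'$ and
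$$\int_\Omega h\sum_jw_j\,[V_j:L]\,d\mu\le K_0\int_\Omega h\,d\mu .$$
\end{lemma}

\begin{proof}
We use Rubio de Francia's algorithm twice. Let $C_1$ be the bound for $\mathcal M_s$ on $L_r$ given by Lemma \ref{Ms}, and put
$$U=\sum_{k\ge0}(2C_1)^{-k}\mathcal M_s^k(h^{1/r}).$$
Then
\begin{equation}\label{U}
h\le U^r,\qquad\int_\Omega U^r\,d\mu\le4\int_\Omega h\,d\mu,\qquad Z_n^s\,\E_nU\le2C_1U .
\end{equation}
In particular $\E_nU\le2C_1U$. By Lemma \ref{MU}, the norm of $M_U$ on $L_t^U$ is at most a constant $C_2$ independent of $h$. Put
$$g_j=\sum_{k\ge0}(2C_2)^{-k}M_U^k(U^\delta f_j),\qquad w_j=\psi_jU^{-\delta}g_j .$$
Then $w_j\ge\psi_jf_j$. Since $1+\delta t=r$ and $\sum_jf_j^t\le4$, we also have
\begin{equation}\label{g}
\E_n^Ug_j\le2C_2g_j,\qquad\sum_j\int_\Omega g_j^tU\,d\mu\le4\int_\Omega U^r\sum_jf_j^t\,d\mu\le64\int_\Omega h\,d\mu .
\end{equation}

\emph{The sum.} By Young's inequality,
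$$\tfrac14w_j\,[V_j:L]=\Delta(V_j,L)^{-\eps}\,U^{-\delta}g_j\le\Delta(V_j,L)^{-D}+U^{-\eps}g_j^t .$$
Multiply by $h$, sum over $j$ and integrate. Since $hU^{-\eps}\le U$, Lemma \ref{net} and \eqref{g} give the required bound, with $K_0$ depending only on $p,d$.

\emph{The $A_q$ condition.} Fix $n$ and $j$, and consider the $\mathcal F_n$-measurable functions
$$\ell=\frac4{[V_j:B_n]\,\Delta(V_j,B_n)^\eps},\qquad c=\ell\,(\E_nU)^{-\delta}\,\E_n^Ug_j .$$
Recall that $[L:B_n]\le Z_n$, $[B_n:L]\le Z_n^{1/a}$ and $\Delta(L,B_n)\le Z_n^\gamma$. Submultiplicativity therefore gives
\begin{equation}\label{psi}
\ell\,Z_n^{-\frac1a-\gamma\eps}\le\psi_j\le\ell\,Z_n^s .
\end{equation}
By \eqref{U}, we have $Z_n^s\lesssim U/\E_nU$ and $U^{-\delta}\lesssim(\E_nU)^{-\delta}$. Hence
$$\E_nw_j\lesssim\ell\,(\E_nU)^{-\delta}\,\frac{\E_n(Ug_j)}{\E_nU}=c .$$
In the other direction, \eqref{psi} and \eqref{g} give
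$$w_j\gtrsim c\,Z_n^{-\frac1a-\gamma\eps}\Big(\frac U{\E_nU}\Big)^{-\delta}.$$
By H\"older's inequality, \eqref{eps} and Lemma \ref{rh},
$$c^a\,\E_nw_j^{-a}\lesssim\E_n\Big(Z_n^{1+a\gamma\eps}\Big(\frac U{\E_nU}\Big)^{a\delta}\Big)\le\Big(\E_nZ_n^{\frac{1+a\gamma\eps}{1-a\delta}}\Big)^{1-a\delta}\lesssim1 .$$
Thus $\E_n(w_j)(\E_nw_j^{-a})^{1/a}\lesssim1$, uniformly in $n$, $j$ and $h$.
\end{proof}

It remains to remove the dependence on $h$, which we do by convexity.

\begin{proof}[Proof of Proposition \ref{core}]
Let $\mathcal K$ be the set of sequences $\mathbf w=(w_j)$ with $w_j\ge\psi_jf_j$ and $[w_j]_{A_q}\le Q'$. It is convex. Put $\Sigma(\mathbf w)=\sum_jw_j[V_j:L]$, fix a probability measure $\mathbb P$ equivalent to $\mu$, and let
$$\mathcal C=\{\Phi\in L_1(\mathbb P):\Phi\ge\Sigma(\mathbf w)\text{ for some }\mathbf w\in\mathcal K\}.$$
This set is convex, and it is nonempty by Lemma \ref{avg}.

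We claim that the constant function $K_0$ lies in the closure of $\mathcal C$. Otherwise the Hahn--Banach theorem gives a real $\Theta\in L_\infty$ and $\kappa>0$ such that
$$\int_\Omega\Theta\Phi\,d\mathbb P>K_0\int_\Omega(\Theta+\kappa)\,d\mathbb P,\qquad\forall\Phi\in\mathcal C .$$
Since $\mathcal C$ is stable under adding nonnegative integrable functions, $\Theta\ge0$. Apply Lemma \ref{avg} to $h=(\Theta+\kappa)\,d\mathbb P/d\mu$. The resulting function $\Sigma(\mathbf w)$ belongs to $\mathcal C$ and violates the last inequality. This proves the claim.

Choose $\mathbf w^k\in\mathcal K$ and $\Phi_k\ge\Sigma(\mathbf w^k)$ with $\Phi_k\to K_0$ in $L_1(\mathbb P)$. For each $j$, the sequence $(w_j^k[V_j:L])_k$ is uniformly integrable. After passing to a diagonal subsequence, it converges weakly in $L_1(\mathbb P)$ to a function that we write as $w_j[V_j:L]$. Taking weak limits in finite sums gives $\sum_jw_j[V_j:L]\le K_0$. By Mazur's lemma, each $w_j$ is an a.e.\ limit of convex combinations of the $w_j^k$. Hence $w_j\ge\psi_jf_j>0$ and $[w_j]_{A_q}\le Q'$. Finally, $\psi_jf_j\ge\chi_{F_j}$.
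\end{proof}

\section{Proofs of Theorem \ref{A} and Theorem \ref{B}}\label{s5}

\begin{proof}[Proof of Theorem \ref{A}]
Let $W\in A_{p;q}$ and take the weights of Proposition \ref{core}. Since $[L:V_j]\le2$ on $F_j$,
\begin{equation}\label{full}
\tfrac12|Lv|^p\le\sum_jw_j|V_jv|^p\le K_0|Lv|^p,\qquad v\in\Cd .
\end{equation}
Also $|V_jv|^p\approx_{p,d}\sum_i|\langle v,V_je_i\rangle|^p$. After relabelling the vectors $V_je_i$ and multiplying the weights by a constant, we obtain \eqref{dec}.

\emph{The case $p=2$.} Put $X=W-(2K_0)^{-1}\sum_jw_jV_j^2$. By \eqref{full}, $\frac12W\le X\le W$. Thus on $F_j$ the matrix $V_j^{-1}XV_j^{-1}$ lies in the compact set $\{A:\frac14I\le A\le2I\}$. Cover this set by finitely many simplices inside the open cone of positive definite matrices, and let $X_1,\dots,X_k$ be their vertices. Barycentric coordinates give measurable functions $0\le m_i\le1$ such that
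$$X=\sum_j\chi_{F_j}\sum_{i=1}^km_iV_jX_iV_j .$$
Choose $c_1=\dots=c_k>0$ so small that $X_0=I-\sum_{i=1}^kc_iX_i$ is positive definite, and put $c_0=1$ and $m_0=0$. Then
$$W=\sum_j\sum_{i=0}^k\Big(\frac{c_iw_j}{2K_0}+m_i\chi_{F_j}\Big)V_jX_iV_j .$$
Since $w_j\ge\chi_{F_j}$, each coefficient is comparable to $w_j$, with constants depending only on $d$. Writing each constant matrix $V_jX_iV_j$ as a sum of $d$ matrices of the form $\xi\xi^*$ gives the exact representation.

\emph{The converse.} Assume \eqref{dec} with $[w_j]_{A_q}\le Q'$. Fix $n$ and put
$$\bar w_j=\E_nw_j,\qquad\rho(v)=\sum_j\bar w_j|\langle v,\xi_j\rangle|^p .$$
The $\xi_j$ span $\Cd$, and $\sum_j\bar w_j|\xi_j|^p\lesssim_{p,d}K\E_n\|W\|<\infty$. So $\rho^{1/p}$ is a.e.\ a norm if $p\ge1$. If $p<1$ it is a $p$-norm, and by Carath\'eodory's theorem it is equivalent to a norm with constants depending on $p,d$. By John's theorem and Lemma \ref{net}, some matrix $R_n$ of the net satisfies $\rho(v)\approx_{p,d}|R_nv|^p$ for all $v$. Taking the first such matrix makes $R_n$ measurable with respect to $\mathcal F_n$. Then
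$$\E_n[L:R_n]\lesssim_{p,d}\sum_i\rho(R_n^{-1}e_i)\lesssim_{p,d}1 .$$
In the same way, the functions $\pi_j=\bar w_j|R_n^{-1}\xi_j|^p$ satisfy $\sum_j\pi_j\lesssim_{p,d}1$. If $|R_nv|=1$, the numbers $\bar w_j|\langle v,\xi_j\rangle|^p$ are at most $\pi_j$, and their sum is comparable to $1$. Jensen's inequality gives
$$(K|Lv|^p)^{-a}\le\Big(\sum_j\bar w_j|\langle v,\xi_j\rangle|^p\,\frac{w_j}{\bar w_j}\Big)^{-a}\lesssim_{p,q,d}\sum_j\pi_j\Big(\frac{\bar w_j}{w_j}\Big)^a .$$
The right side does not depend on $v$. Taking the supremum over $v$ and applying $\E_n$, we get $\E_n([R_n:L]^a)\lesssim_{p,q,d}(KQ')^a$. So a constant multiple of $R_n$ satisfies \eqref{defA}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
For a matrix $B$, put $N(x;B)=\sum_iN(x,Be_i)$, and define $N'(x;B)$ likewise. The triangle inequality gives $N(x;BA)\lesssim_d\|A\|N(x;B)$. Since $L$ and $V_j$ are self-adjoint, it follows that
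$$N_W^p\lesssim_{p,d}[L:V_j]\,N(\cdot\,;V_j)^p,\qquad N'(\cdot\,;V_j)^p\lesssim_{p,d}[V_j:L]\,(N'_W)^p .$$
We apply the hypothesis to the constant vectors $V_je_i$ and the weights $w_j$ of Proposition \ref{core}. This yields
\begin{align*}
\int_\Omega N_W^p\,d\mu&\lesssim_{p,d}\sum_j\int_\Omega N(\cdot\,;V_j)^pw_j\,d\mu\lesssim_{p,d}\varphi(Q')^p\sum_j\int_\Omega N'(\cdot\,;V_j)^pw_j\,d\mu\\
&\lesssim_{p,d}\varphi(Q')^p\int_\Omega(N'_W)^p\sum_jw_j[V_j:L]\,d\mu\le K_0\,\varphi(Q')^p\int_\Omega(N'_W)^p\,d\mu .\qedhere
\end{align*}
\end{proof}

\section{Arbitrary filtrations and proof of Theorem \ref{C}}\label{s6}
In this section $(\mathcal F_n)$ is any filtration on a probability space $(\Omega,\mathcal F,\mathbb P)$, $q=p>1$, and constants depend only on $p,d$. We keep the notation of Subsection \ref{setup}, but we do not use Lemma \ref{rh}. Put
$$\alpha_j=1+[L:V_j],\qquad\beta_j=1+[V_j:L].$$
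By submultiplicativity, for all $i,j$,
\begin{equation}\label{ab}
\beta_i^{-1}\le\frac{\alpha_j}{1+[V_i:V_j]}\le\alpha_i,\qquad\beta_i^{-1}\le\frac{1+[V_j:V_i]}{\beta_j}\le\alpha_i .
\end{equation}
By \eqref{Bn},
\begin{equation}\label{ab2}
\E_n\alpha_i\le3,\qquad\E_n\beta_i^a\lesssim Q^a\qquad\text{on }\{B_n=V_i\}.
\end{equation}
Together these show that $[\alpha_j]_{A_p}\lesssim Q$ and $[\beta_j^{-1}]_{A_p}\lesssim Q$. Hence $[\beta_j^a]_{A_{p'}}\lesssim Q^a$.

Let $\tau_0=1$. On $\{\tau_m<\infty\}$, define the index $J_m$ by $B_{\tau_m}=V_{J_m}$, and on $\{J_m=j\}$ let
$$\tau_{m+1}=\inf\big\{n>\tau_m:\ \E_n\alpha_j>4\E_{\tau_m}\alpha_j\ \text{ or }\ \E_n\beta_j^a>4\E_{\tau_m}\beta_j^a\big\}.$$
If $\tau_m=\infty$, put $\tau_{m+1}=\infty$. By Doob's weak type inequality,
\begin{equation}\label{sparse}
\mathbb P(\tau_{m+1}<\infty\mid\mathcal F_{\tau_m})\le\tfrac12 .
\end{equation}
So the height $H=\max\{m:\tau_m<\infty\}$ is finite a.s. The following lemma is our substitute for \eqref{RH}.

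\begin{lemma}\label{height}
There is $c=c(p,d)\in(0,1)$ such that, with $\lambda=1+c/Q$ and $\nu=1+c/Q^a$,
$$\E_n(\alpha_j\lambda^{H-m})\lesssim1,\qquad\E_n(\beta_j^a\nu^{H-m})\lesssim Q^a\qquad\text{on }\{\tau_m\le n<\tau_{m+1},\ J_m=j\}.$$
\end{lemma}

\begin{proof}
Let $1<t<\infty$, $w\in A_t$ and $0<\theta\le2^{-t}/[w]_{A_t}$. On $\{\tau_l<\infty\}$, \eqref{sparse} and H\"older's inequality give
$$2^{-t}\le\E_{\tau_l}(w\chi_{\{H=l\}})\big(\E_{\tau_l}w^{-\frac1{t-1}}\big)^{t-1}\le[w]_{A_t}\frac{\E_{\tau_l}(w\chi_{\{H=l\}})}{\E_{\tau_l}w}.$$
Hence $\E_{\tau_l}(w\chi_{\{H\ge l+1\}})\le(1-\theta)\E_{\tau_l}(w\chi_{\{H\ge l\}})$. On $\{\tau_m\le n<\tau_{m+1}\}$ we may apply $\E_n$ to this for every $l>m$. We obtain $\E_n(w\chi_{\{H\ge m+k\}})\le(1-\theta)^{k-1}\E_nw$ for $k\ge1$, and so
$$\E_n\big(w(1+\tfrac\theta2)^{H-m}\big)\le\Big(1+\frac\theta2\sum_{k\ge1}(1+\tfrac\theta2)^{k-1}(1-\theta)^{k-1}\Big)\E_nw\le2\E_nw .$$
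Apply this to $\alpha_j\in A_p$ and to $\beta_j^a\in A_{p'}$, and use the definition of $\tau_{m+1}$ and \eqref{ab2}.
\end{proof}

A \emph{principal set of generation $m$} is a set
$$P=\{H\ge m,\ J_0=j_0,\dots,J_m=j_m\},$$
regarded together with its label $(j_0,\dots,j_m)$. Its \emph{children} are the principal sets with labels $(j_0,\dots,j_m,i)$ and the \emph{leaves} $P\cap\{H=m\}\cap F_i$, where $i\ge1$. The children partition $P$, and the leaves of all principal sets partition $\Omega$ up to a null set. The next lemma provides a scalar weight that dominates $W$ on some children and is dominated by $W$ on the others.

\begin{lemma}\label{split}
Let $P$ be a principal set with label $(j_0,\dots,j_m)$, let $j=j_m$, and let $O$ be a union of children of $P$. Then the weight
$$w=\alpha_j\lambda^{H-m}\chi_O+\beta_j^{-1}\nu^{-(p-1)(H-m)}\chi_{P\setminus O}+\chi_{\Omega\setminus P}$$
satisfies $[w]_{A_p}\lesssim Q$.
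\end{lemma}

\begin{proof}
Fix $n$. We check the $A_p$ inequality on three sets of $\mathcal F_n$.

On all of $P$ we have $w\le\alpha_j\lambda^{H-m}$ and $w^{-a}\le\beta_j^a\nu^{H-m}$. Moreover $P\cap\{\tau_m\le n\}\in\mathcal F_n$, and $w=1$ outside $P$. So on $\{\tau_m\le n<\tau_{m+1}\}$, Lemma \ref{height} gives
\begin{equation}\label{two}
\E_nw\lesssim1,\qquad\E_nw^{-a}\lesssim Q^a .
\end{equation}

In particular, these bounds hold at time $\tau_m$ on $\{\tau_m<\infty\}$, while $w=1$ on $\{\tau_m=\infty\}$. By the tower property, \eqref{two} also holds on $\{n<\tau_m\}$.

Finally, let $l>m$ and $G=\{\tau_l\le n<\tau_{l+1},\ J_l=i\}$. On $G$ the indices $J_0,\dots,J_{m+1}$ are known at time $n$. Therefore $G\cap O$, $G\cap(P\setminus O)$ and $G\setminus P$ belong to $\mathcal F_n$. By \eqref{ab}, on each of these sets there is a constant $\kappa>0$ such that
$$\kappa\,\beta_i^{-1}\nu^{-(p-1)(H-l)}\le w\le\kappa\,\alpha_i\lambda^{H-l}.$$
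By Lemma \ref{height}, \eqref{two} holds there for $w/\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
If $G\in\mathcal F_1$, the weight $1+t\chi_{\Omega\setminus G}$ has characteristic $1$. Letting $t\to\infty$ in \eqref{hyp}, we see that $\chi_{\Omega\setminus G}T\chi_G=0$. This applies to the principal sets of generation $0$.

Since $T$ is bounded on $L_p$, Fatou's lemma reduces the theorem to the following situation: $\Omega'$ is a finite union of leaves, $f$ is supported in $\Omega'$, and we estimate $LTf$ on $\Omega'$. For a principal set $P$, let
$$T_Pf=\sum_{P'\ne P''}\chi_{P'}T(\chi_{P''}f),$$
where $P'$ and $P''$ run over the finitely many children of $P$ that meet $\Omega'$. Two distinct leaves in the same principal set of generation $0$ lie in different children of exactly one principal set. Hence, on $\Omega'$,
\begin{equation}\label{tree}
Tf=\sum_{E\text{ leaf}}\chi_ET(\chi_Ef)+\sum_{m\ge0}T_mf,\qquad T_mf=\sum_{P\text{ of generation }m}T_Pf .
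\end{equation}
All sums have finitely many nonzero terms. We shall use that $T$ commutes with constant matrices, and that $\|Ay\|_{Y^d}\lesssim\|A\|\|y\|_{Y^d}$ for $y\in Y^d$.

On a leaf $E\subset F_i$ we may replace $L$ by $V_i$. So \eqref{hyp} with $w=1$ shows that the first sum in \eqref{tree} contributes at most $C\varphi(1)\|Lf\|_{L_p}$.

For the second sum we use the standard decoupling identity: $T_Pf$ is $4$ times the average of $\chi_OT(\chi_{P\setminus O}f)$, where $O$ runs over all unions of those children of $P$ that meet $\Omega'$. Let $m$, $j$ and $w$ be as in Lemma \ref{split}, and write $\varphi_Q=\varphi(CQ)$ with the constant $C$ of that lemma. Then
\begin{align*}
\int_O\|LT(\chi_{P\setminus O}f)\|_{Y^d}^p\,\lambda^{H-m}\,d\mathbb P
&\lesssim\int_O\|T(\chi_{P\setminus O}V_jf)\|_{Y^d}^p\,w\,d\mathbb P\\
&\lesssim\varphi_Q^p\int_{P\setminus O}|V_jf|^pw\,d\mathbb P\\
&\le\varphi_Q^p\int_P|Lf|^p\nu^{-(p-1)(H-m)}\,d\mathbb P .
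\end{align*}
Average over $O$, and then sum over $P$ and $m$. The principal sets of one generation are disjoint, and $\sum_{k\ge0}\nu^{-(p-1)k}\lesssim Q^a$. Thus
$$\int_\Omega\sum_{m\le H}\|LT_mf\|_{Y^d}^p\,\lambda^{H-m}\,d\mathbb P\lesssim Q^a\varphi_Q^p\int_\Omega|Lf|^p\,d\mathbb P .$$
The function $T_mf$ vanishes where $H<m$, and $\sum_{k\ge0}\lambda^{-ak}\lesssim Q$. H\"older's inequality gives
$$\Big\|\sum_mLT_mf\Big\|_{Y^d}^p\lesssim Q^{p-1}\sum_{m\le H}\|LT_mf\|_{Y^d}^p\,\lambda^{H-m}.$$
So the second sum in \eqref{tree} contributes at most $CQ^{(a+p-1)/p}\varphi_Q\|Lf\|_{L_p}$. Since $\frac{a+p-1}p=\frac1{p(p-1)}+\frac1{p'}$, the proof is complete.
\end{proof}

We close this section by showing that \eqref{RH} cannot be dropped from Theorem \ref{A}.

\begin{proposition}\label{example}
There are a filtration and a $2\times2$ weight $W$ with $[W]_{A_2}\le2$ that has no decomposition \eqref{dec} with $p=2$ and $\sup_j[w_j]_{A_2}<\infty$.
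\end{proposition}

\begin{proof}
For $m\ge1$, choose pairwise nonparallel unit vectors $u_1,\dots,u_{2^m}\in\mathbb C^2$ and unit vectors $u_k^\perp\perp u_k$. Choose $0<\delta_m<1$ so small that the sets
$$\Gamma_k=\{\xi:|\xi|=1,\ |\langle u_k^\perp,\xi\rangle|<\delta_m\}$$
are disjoint, and put $\theta_m=\delta_m^2/m$. Let $\Omega_m=\{1,\dots,2^m\}\times\{0,1\}$. Its coordinates are independent, the first is uniform, and the second equals $1$ with probability $\theta_m$. The filtration on $\Omega_m$ reveals the first coordinate by $m$ successive halvings, and then the second coordinate. Put
$$W(k,0)=I,\qquad W(k,1)=I+\theta_m^{-1}u_ku_k^* .$$
Let $\Omega$ be the disjoint union of the $\Omega_m$, with masses $2^{-m}$, and let these sets generate $\mathcal F_1$. Taking $R_n=\sqrt2\,I$ before the second coordinate is revealed, and $R_n=W^{1/2}$ afterwards, we see that $[W]_{A_2}\le2$.

Suppose that \eqref{dec} holds with $[w_j]_{A_2}\le Q'$. We may assume $|\xi_j|=1$. Fix $m\ge2K$ and integrate with respect to the normalized measure on $\Omega_m$. At the point $(k,1)$, testing \eqref{dec} with $u_k$ and $u_k^\perp$ gives
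$$\sum_jw_j\ge\frac1{\theta_m},\qquad\sum_{\xi_j\notin\Gamma_k}w_j\le\frac K{\delta_m^2}\le\frac1{2\theta_m}.$$
By the $A_2$ condition, in each halving either half carries at most the fraction $1-1/(4Q')$ of the $w_j$-mass. Also $\sum_jw_j\le K\operatorname{tr}W$, and $\operatorname{tr}W$ has mean $3$. Since the $\Gamma_k$ are disjoint,
$$\frac12\le\sum_k\sum_{\xi_j\in\Gamma_k}w_j(\{k\}\times\{0,1\})\le\Big(1-\frac1{4Q'}\Big)^m\sum_jw_j(\Omega_m)\le3K\Big(1-\frac1{4Q'}\Big)^m .$$
This is false for large $m$.
\end{proof}

\section{Proof of Corollary \ref{D}}\label{s7}
By homogeneity we may assume $\|b\|_{u,v}\le1$. Writing a bar for $\E_n$, put
$$X=\begin{pmatrix}u^{1/p}&0\\ v^{1/p}b&v^{1/p}\end{pmatrix},\qquad
R_n=\begin{pmatrix}\bar u^{1/p}&0\\ \bar v^{1/p}\,\bar b&\bar v^{1/p}\end{pmatrix},\qquad W=(X^*X)^{p/2}.$$
Then $W^{1/p}$ differs from $X$ by a unitary factor on the left, and
$$XR_n^{-1}=\begin{pmatrix}(u/\bar u)^{1/p}&0\\ (b-\bar b)(v/\bar u)^{1/p}&(v/\bar v)^{1/p}\end{pmatrix},\qquad
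R_nX^{-1}=\begin{pmatrix}(\bar u/u)^{1/p}&0\\ (\bar b-b)(\bar v/u)^{1/p}&(\bar v/v)^{1/p}\end{pmatrix}.$$
The entries of the first matrix have conditional $p$-th moments at most $1$. Those of the second have conditional $p'$-th moments at most $\max\{[u]_{A_p},[v]_{A_p}\}^{p'-1}$. Hence $[W]_{A_p}\lesssim_p[u]_{A_p}+[v]_{A_p}$.

For $g=(f,-bf)$ we have
$$Xg=(u^{1/p}f,\,0),\qquad XTg=\big(u^{1/p}Tf,\ v^{1/p}(bTf-T(bf))\big).$$
The assertion follows by applying Theorem \ref{B} to $g$ if the family is admissible, and Theorem \ref{C} if it is a filtration.\qed

\end{document}
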